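\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\hErr}{\widehat{\mathrm{Err}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}

\title{Estimating prediction error for arbitrary rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many prediction rules involve searching, tuning and thresholding, and so depend discontinuously on their training data. Covariance penalties correct the training error of such a rule on average, but the known consistency results require the rule to be smooth or to have a particular form. We show that in the normal means model with known variance no such condition is needed. Our estimator refits the rule $B$ times along a path of increasingly noisy responses and learns the penalty by retracing the path. For every measurable rule and every mean vector in $\R^n$, its relative mean squared error for the prediction error of the original fit is $O\{(B+1)^{-1/2}+n^{-1/4}\}$. We prove that this is the minimax rate for all $B$ and $n$, and that the second term remains when the rule is completely known. The same method estimates an arbitrarily selected unit contrast to within $O(n^{3/8})$, against $n^{1/2}$ for Scheff\'e's method. It also gives design consistent error estimates for arbitrary rules under Poisson sampling.

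\medskip\noindent
\emph{Key words and phrases:} Coupled bootstrap; Covariance penalty; Horvitz--Thompson; Loss estimation; Minimax rate; Selective inference.

\noindent
\emph{MSC 2020:} Primary 62C20; secondary 62F40, 62D05.
\end{abstract}

\section{Introduction}

A modern prediction rule is often a long sequence of data dependent decisions. Variables are screened, models are compared, tuning parameters are chosen, and the result may be pruned or rounded. Whoever uses the resulting fit needs to know how well it will predict new responses. The error on the training data understates this quantity, by an amount that depends on every decision made along the way.

Covariance penalties are the classical correction. \citet{efron1986,efron2004} showed that the expected understatement is twice the total covariance between fitted and observed values. For linear rules this gives the $C_p$ of \citet{mallows1973}. For weakly differentiable rules under Gaussian noise it gives the unbiased risk estimate of \citet{stein1981}, known as SURE. \citet{johnstone1988} studied SURE as an estimator of the realized loss. \citet{bellec2021} expressed its mean squared error in terms of the Jacobian of the rule, which yields consistency for Lipschitz rules.

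Can prediction error be estimated when nothing is known about the rule? Discontinuities add terms that SURE misses, and these have been analysed for piecewise Lipschitz rules \citep{mikkelsen2018} and for some rules tuned by SURE itself \citep{tibshirani2019}. The general purpose methods refit the rule to perturbed responses \citep{breiman1992,ye1998,efron2004,tian2020}. Closest to our work is the coupled bootstrap of \citet{oliveira2024}. It is unbiased for every rule, but its target is the \emph{expected} error at an \emph{inflated} noise level, and it need not be close to the error of the fit in hand. The variance bounds for the antithetic version of \citet{liu2024} assume weak differentiability, and the wild refitting bounds of \citet{wainwright2025} assume a non-expansive rule.

There is some reason to expect a negative answer. For independent pairs of covariates and responses, \citet{gastpar2024} give learning algorithms whose error cannot be estimated, and \citet{luo2024} show strong limits on black box evaluation. Data fission \citep{leiner2025} and adaptive data analysis \citep{bassily2016,gribelyuk2026} avoid the difficulty by showing the rule only a randomized version of the data. To our knowledge, it has remained open whether a consistent estimator exists for an arbitrary rule applied to the unaltered data, even in the normal means model.

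We show that one does, and we find the optimal rate. A related device is that of \citet{holbrook2020}, who combine Efron's penalty with the weights of \citet{horvitz1952} to carry an error estimate from the distribution that was sampled to the distribution of interest. We reweight between two noise levels. A covariance penalty can be measured directly at a noise level slightly above that of the data, and the weights connecting nearby levels have small variance. This lets us \emph{learn} the penalty from a sequence of refits and then apply it to the original fit. With $n$ responses and $B$ refits, the resulting relative mean squared error is of order
\[
(B+1)^{-1/2}+n^{-1/4}
\]
uniformly over all rules, and no procedure does better. We then return to survey samples, where the same argument works under Poisson sampling.

\section{Prediction error estimation for smooth rules}

Let $y=\mu+\eps$, where $\mu\in\R^n$ is unknown, $n\ge2$ and $\eps\sim N(0,I)$. Any known noise variance can be reduced to this case by scaling. A \emph{rule} is a Borel function $m:\R^n\to\R^n$, and its fit is $\hat\mu=m(y)$. We write $|\cdot|$ for the Euclidean norm. The training error and the prediction error are
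\[
\err=|y-\hat\mu|^2,\qquad \Err=E_0|y^0-\hat\mu|^2=|\hat\mu-\mu|^2+n,
\]
where $E_0$ averages over an independent copy $y^0$ of $y$ with $\hat\mu$ held fixed. Thus $\Err$ is random, and estimating it is the same as estimating the loss of the fit. Throughout, $c$ and $C$ denote positive absolute constants.

\subsection{The covariance penalty}

The following result underlies the methods cited above.

\begin{theorem}[The optimism theorem; \citealp{efron1986,efron2004}]
If $E|\hat\mu|^2<\infty$, then
\[
E(\Err)=E(\err)+2\sum_{i=1}^n\mathrm{cov}(\hat\mu_i,y_i).
\]
\end{theorem}

We need the identity behind this theorem before expectations are taken. With $h=h(y)=m(y)-y$,
\begin{equation}\label{eq:identity}
\Err=\err+2n+2\ip{h}{\eps}+(|\eps|^2-n).
\end{equation}
The last term has mean zero and variance $2n$, so everything depends on $\ip{h}{\eps}$. SURE replaces this inner product by the divergence of $h$. For a general rule, the inner product need not be close to the divergence, or even to its own expectation (Section~\ref{sec:example}).

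A \emph{procedure with $B$ refits} observes $y$ and $m(y)$, evaluates $m$ at up to $B$ further points, and reports an estimate $\hErr$. The points may be chosen adaptively and at random. The procedure has no other knowledge of $m$. We judge it by its relative mean squared error and define
\begin{equation}\label{eq:minimax}
\mathcal R(n,B)=\inf_{\hErr}\ \sup_{m,\mu}\ \frac{E(\hErr-\Err)^2}{E(\Err^2)},
\end{equation}
where the supremum is over all pairs with $E(\Err^2)<\infty$.

\section{Prediction error estimation for arbitrary rules}

We estimate $\ip{h}{\eps}$ by $\ip{h}{\bar p}$, where $\bar p$ is a prediction of the noise vector. No prediction can be accurate in all directions. However, $\bar p$ only needs to be accurate in the direction that the rule chooses, and refits show which directions the rule tends to choose.

Fix $\delta\in(0,1)$, a Borel function $h:\R^n\to\R^n$, and a Borel step size $\eta:\R^n\to[0,\infty)$ with $\eta|h|^2\le1$. Generate the path
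\[
y_0=y,\qquad y_b=y_{b-1}+\sqrt\delta\,\omega_b\quad(b\ge1),
\]
with independent $\omega_b\sim N(0,I)$. Here subscripts index points of the path. Let $\Pi$ be the projection onto the ball $\{p:|p|\le\sqrt n\}$. For a \emph{horizon} $t\ge0$, start from $p=0$ and, for $b=t,t-1,\dots,1$, update
\begin{equation}\label{eq:update}
p\ \leftarrow\ \Pi\Big(p+\eta(y_b)\,h(y_b)\,\Big\langle h(y_b),\ \frac{y_b-y_{b-1}}{\delta}-p\Big\rangle\Big).
\end{equation}
Call the result $p_t$, and put $\bar p=(B+1)^{-1}\sum_{t=0}^Bp_t$. This requires $h$ at $y_1,\dots,y_B$ and $O(B^2n)$ further operations.

The quantity $\ip{h(y_b)}{y_b-y_{b-1}}/\delta$ is a one draw covariance estimate of the kind used by \citet{breiman1992} and \citet{oliveira2024}. We use these estimates as the responses in an online least squares fit. The potential function below is the standard one for such fits \citep{cesabianchi1996}, and telescoping over noise levels recalls the analysis of stochastic localization \citep{eldan2020,elalaoui2022}. The extra step is a reweighting, which expresses the guarantee at the original noise level.

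\begin{lemma}[Learning the penalty]\label{lem:main}
Suppose that $n^{-1}\le\delta\le n^{-1/2}$, and write $h=h(y)$ and $\eta=\eta(y)$. For every $\mu$ and $B\ge0$,
\[
\frac1{B+1}\sum_{t=0}^BE\big\{\eta\,\ip{h}{\eps-p_t}^2\big\}
\le\frac{n}{B+1}+15\,\delta n^{3/2}+\frac1\delta E\big(\eta^2|h|^4\big).
\]
\end{lemma}

\begin{proof}
The vector $p_t$ is a fixed function of $(y_0,\dots,y_t)$. Let $\Phi_t(v)$ be the expectation of $|y_0-\mu-p_t|^2$ when the path starts from $y_0\sim N(\mu,vI)$. We compare $\Phi_{t+1}(1-\delta)$ first with $\Phi_t(1)$ and then with $\Phi_{t+1}(1)$.

For the first comparison, we extend the path by one unobserved point. Let $Z\sim N(0,I)$ be independent of the path, and put
\[
\alpha=\sqrt{\delta(1-\delta)},\qquad D=\delta\eps+\alpha Z,\qquad y_{-1}=y-D.
\]
The vectors $y_{-1}-\mu$ and $D$ are jointly normal and uncorrelated, with covariance matrices $(1-\delta)I$ and $\delta I$. Hence $(y_{-1},y_0,\dots,y_t)$ is distributed as a path started from $N(\mu,(1-\delta)I)$. Applied to this path with horizon $t+1$, the recursion first computes $p_t$ and then returns $\Pi(p')$, where
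\[
p'=p_t+\eta h\ip{h}{D/\delta-p_t}.
\]
Writing $e=\eps-p_t$, we have
\[
y_{-1}-\mu-p'=\big\{e-\eta h\ip{h}{e}-\delta\eps\big\}-\Big(\alpha I+\frac\alpha\delta\,\eta hh^T\Big)Z .
\]
The two terms on the right are orthogonal in expectation, because $Z$ is independent of the path. Since $\eta|h|^2\le1$,
\[
|e-\eta h\ip he|^2\le|e|^2-\eta\ip he^2 .
\]
Also $|e|\le|\eps|+\sqrt n$, so $E(2\delta|e||\eps|+\delta^2|\eps|^2)\le5\delta n$. The first term therefore has mean square at most $\Phi_t(1)-E(\eta\ip he^2)+5\delta n$. Given the path, the second term has mean square
\[
n\alpha^2+2(1-\delta)\eta|h|^2+\frac{1-\delta}{\delta}\,\eta^2|h|^4\le\delta n+2+\frac{\eta^2|h|^4}{\delta}.
\]

To account for the projection, note that $\ip{p'-\Pi p'}{\Pi p'-\Pi x}\ge0$ for every $x$. Consequently
\[
|x-p'|^2-|x-\Pi p'|^2\ge|p'-\Pi p'|^2+2\ip{p'-\Pi p'}{\Pi x-x}\ge-|x-\Pi x|^2 .
\]
For $x=y_{-1}-\mu$, which is distributed as $\sqrt{1-\delta}\,\eps$, we have
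\[
E|x-\Pi x|^2\le E(|\eps|-\sqrt n)^2\le E(|\eps|^2-n)^2/n=2.
\]
Adding these bounds and using $\delta n\ge1$ gives
\begin{equation}\label{eq:onestep}
\Phi_{t+1}(1-\delta)\le\Phi_t(1)-E\big(\eta\ip he^2\big)+10\,\delta n+\delta^{-1}E(\eta^2|h|^4).
\end{equation}

For the second comparison, let $W$ be the ratio of the $N(\mu,(1-\delta)I)$ density to the $N(\mu,I)$ density, evaluated at $y$. Then $\Phi_{t+1}(1-\delta)=E(W|\eps-p_{t+1}|^2)$, and a Gaussian integral gives
\[
E(W-1)^2=(1-\delta^2)^{-n/2}-1\le\exp(n\delta^2)-1\le2n\delta^2 .
\]
Because $E|\eps|^4\le2n^2$, we have $E|\eps-p_{t+1}|^4\le(1+2^{1/4})^4n^2\le23n^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:reweight}
\Phi_{t+1}(1)\le\Phi_{t+1}(1-\delta)+7\,\delta n^{3/2}.
\end{equation}
Combine \eqref{eq:onestep} and \eqref{eq:reweight}, using $10n\le8n^{3/2}$, and sum over $t=0,\dots,B$. The result follows from $\Phi_0(1)=n$ and $\Phi_{B+1}(1)\ge0$.
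\end{proof}

Although the refits use noisier data, the bound involves $h$ only at the original $y$. Nothing is assumed about how the rule behaves along the path.

We can now define the estimator. Take $h(x)=m(x)-x$ and
\[
\delta=\frac1n,\qquad r=\frac1{B+1}+\frac1{\sqrt n},\qquad\kappa=\frac{\sqrt r}{n},\qquad\eta(x)=\min\{\kappa,|h(x)|^{-2}\}.
\]
The \emph{path estimator} of the prediction error is
\begin{equation}\label{eq:estimator}
\hErr=\err+2n+2\ip{m(y)-y}{\bar p}.
\end{equation}

\begin{theorem}[Consistency for every rule]\label{thm:upper}
For every rule $m$, every $\mu\in\R^n$ and every $B\ge0$, the path estimator satisfies
\[
E(\hErr-\Err)^2\le C\big\{(B+1)^{-1/2}+n^{-1/4}\big\}\,E(\Err^2).
\]
\end{theorem}

\begin{proof}
Let $H=E|h|^4$. Since $|h|\le|\hat\mu-\mu|+|\eps|$ and $\Err\ge n$,
\begin{equation}\label{eq:H}
H\le8E(\Err^2)+16n^2\le24\,E(\Err^2),
\end{equation}
and we may assume that this is finite. Put $e_t=\eps-p_t$. On the event $\kappa|h|^2\le1$ we have $\eta=\kappa$, so Lemma~\ref{lem:main} gives
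\[
\frac1{B+1}\sum_{t=0}^BE\big(\ip h{e_t}^2;\ \kappa|h|^2\le1\big)\le\frac{15nr+n\kappa^2H}{\kappa}=\sqrt r\,(15n^2+H).
\]
On the complementary event we use $|e_t|^2\le8n+2(|\eps|-\sqrt n)^2$ to obtain
\[
\ip h{e_t}^2\le8n\kappa|h|^4+2|h|^2(|\eps|-\sqrt n)^2 .
\]
Now $E(|\eps|-\sqrt n)^4\le E(|\eps|^2-n)^4/n^2=12(n+4)/n\le36$. The expectation of the right side is thus at most
\[
8\sqrt r\,H+12\sqrt H\le8\sqrt r\,H+6(n+H/n)\le\sqrt r\,(6n^2+14H),
\]
because $\sqrt r\ge1/n$. By convexity, $E\ip h{\eps-\bar p}^2\le\sqrt r\,(21n^2+15H)$. Finally, \eqref{eq:identity} shows that
\[
E(\hErr-\Err)^2\le8E\ip h{\eps-\bar p}^2+4n .
\]
The theorem follows from \eqref{eq:H} and $\sqrt r\le(B+1)^{-1/2}+n^{-1/4}$.
\end{proof}

\subsection{Selected contrasts}

Suppose that the data are used to select a vector $u(y)$ with $|u(y)|\le1$, and that we wish to estimate $\ip{u(y)}{\mu}$. The naive estimate $\ip{u(y)}{y}$ can be wrong by about $\sqrt n$. This is also the order of Scheff\'e's simultaneous intervals, which protect against every selection rule at once \citep[see][]{berk2013}. Being able to rerun the selection reduces the order.

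\begin{corollary}[Estimation after arbitrary selection]\label{cor:contrast}
Let $u$ be any Borel function with $|u|\le1$, and compute $\bar p$ with $h=u$, $\eta=1$ and $\delta=n^{-3/4}$. For every $\mu$,
\[
E\big\{\ip{u(y)}{y-\bar p}-\ip{u(y)}{\mu}\big\}^2\le\frac n{B+1}+16\,n^{3/4}.
\]
\end{corollary}

\begin{proof}
The error is $\ip{u(y)}{\eps-\bar p}$. Apply Lemma~\ref{lem:main} and convexity.
\end{proof}

With $B\ge n^{1/4}$, Chebyshev's inequality gives an interval of half-width $(17/a)^{1/2}n^{3/8}$ and coverage at least $1-a$.

The corollary also covers rules whose error has no finite moments. Take $u=h/|h|$, with $u=0$ where $h=0$, and use the resulting $\bar p$ in \eqref{eq:estimator}. Since $|h|^2\le2\Err+2|\eps|^2$ and $\Err\ge n$, identity \eqref{eq:identity} gives
\[
\hErr/\Err=1+O_p(n^{-1/8})
\]
uniformly over all rules and all means, again with $B\ge n^{1/4}$.

\subsubsection{Example: a rapidly alternating rule}\label{sec:example}

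The following rule illustrates why an average penalty is not enough. Let $z(y)$ round $y$ to a grid of very small mesh $\ell$. Let $\sigma(y)$ be $+1$ or $-1$ according to the parity of the integer part of the first coordinate of $y/\ell$. Take $m(y)=\{1+\sigma(y)\}z(y)$ and $\mu=0$. For large $n$ we have $\err\approx n$, while $\Err\approx5n$ or $\Err\approx n$ according to the sign $\sigma(y)$. Each case has probability one half.

The Jacobian vanishes almost everywhere, so the formal SURE reports about $n$. The exact covariance penalty gives about $3n$. A penalty averaged over random perturbations much larger than $\ell$ is nearly independent of $\sigma(y)$, and so cannot distinguish the two cases.

In contrast, $h(y_b)\approx\pm y_b$, and the update \eqref{eq:update} is unaffected by the sign. The refits lead to $\bar p\approx y$. The sign of the actual fit then enters through $\ip{h(y)}{\bar p}\approx\sigma(y)n$, and \eqref{eq:estimator} reports about $3n+2\sigma(y)n$, as it should.

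\section{Optimality of the path estimator}

We now show that both terms in Theorem~\ref{thm:upper} are necessary. Each proof finds two explanations of the same data under which $\ip h\eps$ takes very different values.

\subsection{A rule whose error is hard to estimate}

The first construction is a random code at the edge of decodability, where the information density fluctuates on the scale $\sqrt n$ \citep[see][]{polyanskiy2010}. With probability of order $n^{-1/2}$, the data leave it unclear whether a nearby codeword is the true mean.

\begin{lemma}[An ambiguous direction]\label{lem:code}
Let $n\ge64$. There exist $\gamma\in[1/(10\sqrt n),1]$, a random pair $(\cC,\mu)$ independent of $\eps$, and a Borel function $w=w(\cC,y)$ with $|w|\in\{0,1\}$, such that $P(w\ne0)\le2\gamma$ and
\[
E\big\{(T-\ip w\eps)^2;\ w\ne0\big\}\ge\frac{\gamma n}{96}
\]
for every, possibly randomized, statistic $T$ of $(\cC,y)$.
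\end{lemma}

\begin{proof}
Let $\phi$ and $f_0$ be the densities of $N(0,I)$ and $N(0,2I)$. Consider first $x\sim N(0,I)$ and $y\mid x\sim N(x,I)$, and set
\[
\iota(x,y)=\log\frac{\phi(y-x)}{f_0(y)}=\frac n2\log2+\frac{|y|^2}4-\frac{|y-x|^2}2 .
\]
This variable has mean $(n/2)\log2$ and variance $n/2$. Also $x-y/2\sim N(0,I/2)$. By Chebyshev's inequality, with probability at least $3/4$ both
\[
|\iota-(n/2)\log2|\le2\sqrt n\qquad\text{and}\qquad|x-y/2|^2\ge n/4 .
\]
This range of $\iota$ is positive and meets at most $7\sqrt n$ intervals $[j\log2,(j+1)\log2)$. Hence there is an integer $M=2^j\ge1$ for which
\[
A=\{(x,y):\ M\le\exp\iota(x,y)<2M,\ \ |x-y/2|^2\ge n/4\}
\]
has probability $\gamma\ge1/(10\sqrt n)$. For fixed $y$, let $q(y)$ be the probability that $(x,y)\in A$ when $x\sim N(0,I)$. Because $\phi(y-x)\ge Mf_0(y)$ on $A$,
\begin{equation}\label{eq:q}
Mq(y)\le1,\qquad\int Mq(y)f_0(y)\,dy\le\gamma .
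\end{equation}

Let $\cC=(x_1,\dots,x_M)$ have independent $N(0,I)$ entries. With probability one half, draw $\mu\sim N(0,I)$ independently of $\cC$; call this $H_0$. Otherwise set $\mu=x_J$ with $J$ uniform; call this $H_1$. Let $F$ be the event that $(x_j,y)\in A$ for exactly one $j$, and call that codeword $x_*$. Define $w=(x_*-y/2)/|x_*-y/2|$ on $F$ and $w=0$ elsewhere.

Under either hypothesis, $y$ has density $f_0$ and is independent of the codewords other than $\mu$. So \eqref{eq:q} gives $P(F)\le2\gamma$ and
\begin{equation}\label{eq:planted}
P(F,\ x_*=\mu\mid H_1)\ge\gamma(1-1/M)^{M-1}\ge\gamma/3 .
\end{equation}

Fix $\cC$ and a value of $y$ in $F$. Hypothesis $H_0$ contributes density $f_0/2$, and under it $\ip w\eps$ has conditional mean $\ip w{y/2}$. The event that $H_1$ holds with $\mu=x_*$ contributes density $f_1/2$, where $f_1=\phi(y-x_*)/M<2f_0$. On that event $\ip w\eps=\ip w{y/2}-|x_*-y/2|$. The squared distance between these two values is at least $n/4$, so the squared distances from $T$ to them sum to at least $n/8$. Therefore
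\[
E\big\{(T-\ip w\eps)^2;\ F\big\}\ge\frac n8\,E_{\cC}\int_F\frac{f_1}4\,dy=\frac n{32}\,P(F,\ x_*=\mu\mid H_1),
\]
and \eqref{eq:planted} completes the proof.
\end{proof}

\subsection{The minimax rate}

\begin{theorem}[Minimax rate for prediction error]\label{thm:lower}
For all $n\ge2$ and $B\ge0$,
\[
c\big\{(B+1)^{-1/2}+n^{-1/4}\big\}\le\mathcal R(n,B)\le C\big\{(B+1)^{-1/2}+n^{-1/4}\big\}.
\]
Moreover, for each $n$ there is a single rule for which every estimator, even one designed for that rule, has relative mean squared error at least $cn^{-1/4}$ at some $\mu$.
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. For the lower bounds we place a prior on $(m,\mu)$. The supremum of the ratio in \eqref{eq:minimax} is at least the prior mean of the numerator divided by the prior mean of the denominator. All expectations below include the prior.

For $m(y)=y$ and $\mu\sim N(0,I)$, the posterior variance of $\Err$ is at least $n/2$, and $E(\Err^2)\le5n^2$. This gives the lower bound $1/(10n)$, which settles the theorem for $n$ below any absolute constant. We may therefore take $n$ large.

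Given $\hErr$, put $T=(\hErr-\err-2n)/2$. By \eqref{eq:identity},
\begin{equation}\label{eq:reduce}
E(\hErr-\Err)^2\ge2E(T-\ip h\eps)^2-2n .
\end{equation}
Also $\Err\le2|h|^2+2|\eps|^2+n$, so
\begin{equation}\label{eq:denom}
E|h|^4\le2n^2\quad\text{implies}\quad E(\Err^2)\le51n^2 .
\end{equation}

\emph{A known rule.} In Lemma~\ref{lem:code}, take $h=aw$ with $a^2=n/\sqrt\gamma$. Then $E|h|^4\le2n^2$. Every estimator based on $(\cC,y)$ has $E(T-\ip h\eps)^2\ge\sqrt\gamma\,n^2/96$. By \eqref{eq:reduce} and \eqref{eq:denom}, the Bayes risk for estimating $\Err$ is at least $cn^{-1/4}E(\Err^2)$. The same inequality must hold conditionally on some value of $\cC$. That value defines the required rule, and it follows that $\mathcal R(n,B)\ge cn^{-1/4}$ for every $B$.

\emph{A limited number of refits.} It remains to prove $\mathcal R(n,B)\ge c(B+1)^{-1/2}$ for $B\le\sqrt n$. Put $\beta=1/(2B+2)$ and $a^2=n/\sqrt\beta$. Tile $\R^n$ by half-open cubes $Q$ of side $1/(4\sqrt n)$, with centres $z_Q$. Draw $\mu\sim N(0,I)$ and independent labels $\sigma_Q$ equal to $-1,0,1$ with probabilities $\beta/2,1-\beta,\beta/2$. Define $m(x)=x+h(x)$, where
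\[
h(x)=a\,\sigma_Q\,\frac{\mu-z_Q/2}{|\mu-z_Q/2|}\qquad(x\in Q).
\]
Then $E|h(y)|^4=\beta a^4=n^2$.

Let $z$ and $\sigma$ be the centre and label of the cube containing $y$. Let $T_0$ be the value that $T$ would take if every other cube had label zero. It is a function of $y$, $h(y)$ and the procedure's random numbers. The run that produces $T_0$ visits at most $B$ other cubes. Their actual labels are independent of $\mu$, $y$, $\sigma$ and the random numbers. Given these variables, $T=T_0$ with probability at least $1-B\beta\ge1/2$. Hence
\[
E(T-\ip h\eps)^2\ge\tfrac12E(T_0-\ip h\eps)^2 .
\]

Now condition on $y$ and the random numbers. The vector $V=\mu-z/2$ has the $N((y-z)/2,I/2)$ density, say $f$, and is independent of $\sigma$. We have
\[
h=a\sigma V/|V|,\qquad\ip h\eps=\ip h{y-z/2}-a\sigma|V| .
\]
Replacing $(\sigma,V)$ by $(-\sigma,-V)$ leaves $h$ and $T_0$ unchanged. When $\sigma\neq0$, it moves $\ip h\eps$ by $2a|V|$. Pairing these two outcomes shows that the conditional mean of $(T_0-\ip h\eps)^2$ is at least
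\[
\beta a^2\int\min\{f(v),f(-v)\}\,|v|^2\,dv .
\]
Since $|y-z|\le1/8$, the total variation distance between the laws of $V$ and $-V$ is at most $1/8$. Also $P(|V|^2\ge n/4\mid y)\ge P(\chi^2_n\ge n/2)\ge7/8$. The integral is thus at least $3n/16$, and
\[
E(T-\ip h\eps)^2\ge\tfrac3{32}\sqrt\beta\,n^2 .
\]
Because $\sqrt\beta\ge n^{-1/4}/2$, the term $2n$ in \eqref{eq:reduce} is negligible for large $n$. The bound follows from \eqref{eq:denom}.
\end{proof}

Thus about $\sqrt n$ refits are as useful as complete knowledge of the rule. The same construction shows that a polynomial price in Corollary~\ref{cor:contrast} is unavoidable, although the exponents do not match.

\begin{proposition}[A lower bound for selected contrasts]\label{prop:contrast}
For all large $n$ there is a Borel function $u$ with $|u|\le1$ such that every estimator $T$ has $\sup_\mu E\{T-\ip{u(y)}\mu\}^2\ge cn^{2/3}$.
\end{proposition}

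\begin{proof}
Form $K=\lfloor n^{1/3}\rfloor$ disjoint blocks of $d=\lfloor n^{2/3}\rfloor$ coordinates, and set the remaining means to zero. Apply Lemma~\ref{lem:code} independently in each block. Let $u$ be the first nonzero $w$, padded with zeros, and let $u=0$ if there is none. Estimating $\ip u\mu$ is equivalent to estimating $\ip u\eps$.

Put $\rho=\min(1,2\gamma)$. Applying the lemma to each block conditionally on the others bounds the Bayes risk below by
\[
\sum_{k=1}^K(1-\rho)^{k-1}\frac{\gamma d}{96}\ge\{1-\exp(-K\rho)\}\frac d{192}.
\]
Here $K\rho\ge K/(5\sqrt d)\ge1/10$. The bound holds conditionally on some choice of the codes, which defines $u$.
\end{proof}

\section{Prediction error under Poisson sampling}

The argument of Lemma~\ref{lem:main} also applies to survey samples, with deletion of units in place of added noise. Consider a fixed population of responses $y_1,\dots,y_N\in[0,1]$, where subscripts now index units. Covariates are known for every unit. The sample $s$ includes unit $i$ independently with known probability $\pi_i\in(0,1/2]$. Put
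\[
n=\sum_{i=1}^N\pi_i,\qquad n_*=N^2\Big/\sum_{i=1}^N\pi_i^{-1},
\]
so that $n_*\le n$, and assume $n\ge1$. A rule maps any sample and its responses to predictions $m(s)\in[0,1]^N$. The target is the finite population error $\Err=|y-m(s)|^2/N$.

Set $\delta=n^{-3/4}/2$ and $s_0=s$. Obtain $s_b$ from $s_{b-1}$ by deleting each unit independently with probability $\delta$. Define the Horvitz--Thompson type vector $z_b$ by
\[
z_{b,i}=y_i\,1(i\in s_b)+\frac{y_i}{r_i}\,1(i\in s_{b-1}\setminus s_b),\qquad r_i=\frac{\delta\pi_i}{(1-\delta)(1-\pi_i)}\le1 .
\]
Compute $\bar p$ as before, but with the update
\[
p\leftarrow\Pi\big(p+m(s_b)\ip{m(s_b)}{z_b-p}/N\big),
\]
where $\Pi$ now projects onto $[0,1]^N$. The estimator is
\[
\hErr=\frac1N\Big\{\sum_{i\in s}\frac{y_i^2}{\pi_i}-2\ip{m(s)}{\bar p}+|m(s)|^2\Big\}.
\]

\begin{theorem}[Design consistency for every rule]\label{thm:poisson}
For every population and every rule,
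\[
E(\hErr-\Err)^2\le C\Big(\frac1{B+1}+\frac{n^{3/4}}{n_*}\Big).
\]
\end{theorem}

\begin{proof}
Let $\Phi_t=E|y-p_t|^2/N$. Let $\Phi_t^-$ be the same expectation when $s_0$ has inclusion probabilities $\pi_i/(1-\delta)$, with the update unchanged.

Form $s_{-1}$ by adding each unit outside $s$ independently with probability $r_i$. Then $s_{-1}$ is a Poisson sample with probabilities $\pi_i/(1-\delta)$, and $s$ arises from it by one round of deletion. Write $m=m(s)$. Given $s_0,s_1,\dots$, the vector $z_0$ has mean $y$, and $\ip m{z_0}$ has variance at most $\sum_ir_i^{-1}\le N^2/(\delta n_*)$. Since $|m|^2\le N$ and projection cannot increase the distance to $y$, expanding one update gives
\[
\Phi^-_{t+1}\le\Phi_t-E\big(\ip m{y-p_t}/N\big)^2+\frac1{\delta n_*}.
\]
The ratio $W$ of the probabilities of $s$ under the two designs satisfies
\[
E(W-1)^2=\prod_{i=1}^N\Big\{1+\frac{\delta^2\pi_i}{(1-\delta)^2(1-\pi_i)}\Big\}-1\le\exp(8\delta^2n)-1\le26\,\delta^2n,
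\]
because $8\delta^2n\le2$. As $|y-p_{t+1}|^2/N$ lies in $[0,1]$, it follows that $\Phi_{t+1}\le\Phi^-_{t+1}+6\delta\sqrt n$. Summing over $t$ and using convexity, we obtain
\[
E\big(\ip m{y-\bar p}/N\big)^2\le\frac1{B+1}+6\delta\sqrt n+\frac1{\delta n_*}.
\]
Finally, $N^{-1}\sum_{i\in s}y_i^2/\pi_i$ is unbiased for $|y|^2/N$ with variance at most $1/n_*$. Substitute $\delta$ and use $n_*\le n$.
\end{proof}

When $n_*$ is of order $n$, the mean squared error is $O(n^{-1/4})$ with $n^{1/4}$ refits. The randomness of the sample size is essential, as a finite field example in the spirit of \citet{gastpar2024} shows. Take any design of fixed size $n\le N/2$ and a prime $q\ge N$. Let $y_i=f(i)/q$, where $f$ is either a uniformly random function on the integers modulo $q$ or a uniformly random polynomial of degree less than $n$. The sampled responses have the same distribution in both cases. The rule that interpolates them by a polynomial has $\Err=0$ in the second case. In the first case, the conditional mean of $\Err$ given the sample is at least $1/32$. Every estimator therefore has mean squared error at least $1/4096$ for some population.

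\section{Discussion}

In the normal means model, the prediction error of any rule can be estimated consistently from the data on which the rule was trained. Smoothness and stability affect only the rate. The path estimator attains the minimax relative mean squared error for every number of refits. It does so by learning a penalty that depends on the realized fit, and by reweighting between noise levels to show that the penalty remains valid for the original data.

The worst case rate is slow, and we have neither optimized the constants nor studied the estimator numerically. For Lipschitz rules SURE remains preferable. It would be useful to have a single estimator that matches SURE on such rules while retaining Theorem~\ref{thm:upper}. Our proofs also rely on Gaussian noise with known variance, or on a known Poisson design.

Two rates are left undetermined. For selected unit contrasts, Corollary~\ref{cor:contrast} and Proposition~\ref{prop:contrast} place the minimax mean squared error between $n^{2/3}$ and $n^{3/4}$. For Poisson sampling we have proved an upper bound only.

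\end{document}
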